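\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\bA{\mathbb A}\def\CC{\mathbb C}\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}\def\TT{\mathbb T}
\def\bG{\mathbf G}\def\bH{\mathbf H}\def\bP{\mathbf P}\def\bI{\mathbf I}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cG{\mathcal G}
\def\cI{\mathcal I}\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cU{\mathcal U}\def\cZ{\mathcal Z}
\def\ff{\boldsymbol f}\def\fg{\boldsymbol g}
\def\balp{\boldsymbol\alpha}\def\bkap{\boldsymbol\kappa}\def\bchi{\boldsymbol\chi}
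\def\sh{\mathsf h}
\def\GL{\mathrm{GL}}\def\U{\mathrm U}\def\SO{\mathrm{SO}}
\def\Ad{\mathrm{Ad}}\def\As{\mathrm{As}}\def\Ev{\mathrm{Ev}}
\def\RS{\mathrm{RS}}\def\FR{\mathrm{FR}}\def\Pet{\mathrm{Pet}}
\def\Hom{\mathrm{Hom}}\def\Frac{\mathrm{Frac}}\def\Res{\mathrm{Res}}
\def\ord{\mathrm{ord}}\def\diag{\mathrm{diag}}\def\Tr{\mathrm{Tr}}
\def\sm{\mathrm{sm}}\def\trs{{}^t\!}

\begin{document}

\title{$(2n+2)$-variable $p$-adic $L$-functions for $\U(n+1)\times\U(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to Hida families on $\U(n+1)$ and $\U(n)$ a $p$-adic $L$-function in which the cyclotomic variable moves along with the weights. It interpolates all critical values in balanced weights, divided by adjoint $L$-values, with the factors of Coates and Perrin-Riou. The CM field, the prime $p$ and the tame ramification are arbitrary. For $n=2$ the five-variable function of Hsieh and Yamana is recovered on the central hyperplane.
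\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we interpolate the critical values, central or not, of the Rankin--Selberg $L$-series of a pair of Hida families on $\U(n+1)$ and $\U(n)$. Hsieh and Yamana \cite{HY} treated the central values for $n=2$ and obtained a function of five variables. We supply the sixth, cyclotomic, variable and keep adjoint $L$-values as the periods. We do so in every rank, and without their hypotheses on $p$, on the level and on the residual representations.

The prime $p$ is arbitrary. We identify $\CC$ with $\overline\QQ_p$ by a fixed isomorphism.

\subsection{Hida families on $\U(m)$ and their base change}

Let $F$ be a totally real field of degree $d$ and $E$ a totally imaginary quadratic extension, with conjugation $c$ and quadratic character $\eta$. Put $E_v=E\otimes\QQ_v$ and $F_v=F\otimes\QQ_v$ for a place $v$ of $\QQ$. The letter $\sigma$ runs over the embeddings $E\to\CC$, and $\sigma|w$ means that $\sigma$ induces the $p$-adic place $w$.

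The $L$-functions of unitary groups are defined through base change, so we describe a family on $\U(m)$ by its base change. A cuspidal automorphic representation $\Pi$ of $\GL_m(\bA_E)$ is \emph{polarized of weight} $\lambda$ if $\Pi^c\simeq\Pi^\vee$ and $\Pi_\infty$ has the infinitesimal character of the algebraic representation of highest weight $\lambda=(\lambda_{\sigma,1}\geq\dots\geq\lambda_{\sigma,m})_\sigma$. Put
\[a_{\sigma,i}=\lambda_{\sigma,i}+\tfrac{m+1}2-i.\]
We call $\Pi$ \emph{ordinary} if $\Pi_p$ is a constituent of the principal series attached to characters $\mu_1,\dots,\mu_m$ of $E_p^\times$ with
\begin{equation}\label{eq:ord}
\ord_p\mu_{i,w}(p)=-\sum_{\sigma|w}a_{\sigma,i}\qquad(w|p).
\end{equation}
Equivalently, the character
\[\kappa(t)=\prod_{i=1}^m\mu_i(t_i)|t_i|^{i-\frac{m+1}2}\prod_\sigma\sigma(t_i)^{\lambda_{\sigma,i}}\]
of $(E_p^\times)^m$ takes values in $p$-adic units. Condition \eqref{eq:ord} determines the order of the $\mu_i$. Hence
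\begin{equation}\label{eq:csd}
a_{\sigma c,i}=-a_{\sigma,m+1-i},\qquad\mu_i^c=\mu_{m+1-i}^{-1},\qquad\kappa_i^c=\kappa_{m+1-i}^{-1}.
\end{equation}

Let $\bI$ be a normal complete Noetherian local domain of characteristic $0$ with finite residue field of characteristic $p$. Let $\cO$ be the integral closure of $\ZZ_p$ in $\bI$, and embed it in $\overline\QQ_p$. A \emph{point} is an $\cO$-algebra homomorphism $Q:\bI\to\overline\QQ_p$. To \emph{enlarge} $\cO$ is to replace it by the integers $\cO'$ of a finite extension and $\bI$ by the normalization of $\bI\otimes_\cO\cO'$; this does not change the set of points. Let $S\ni p$ be a finite set of primes and $\TT_m$ the spherical Hecke algebra of $\GL_m$ over $E$ away from $S$, with coefficients in $\ZZ$.

\begin{definition}
Let $\ff=(\balp,\bkap)$ consist of a homomorphism $\balp:\TT_m\to\bI$ and a continuous character $\bkap:(E_p^\times)^m\to\bI^\times$. A point $Q$ is \emph{arithmetic} if $Q\circ\balp$ and $Q\circ\bkap$ are the Hecke eigensystem and the character $\kappa$ of an ordinary polarized representation $\Pi_Q$ unramified outside $S$. We call $\ff$ a \emph{Hida family of rank $m$} if the arithmetic points are Zariski dense.
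\end{definition}

A Hida family on a definite unitary group as in \cite{Ger,HY}, with absolutely irreducible residual Galois representation, gives such a pair. One reads off $\balp$ from the characteristic polynomials of Frobenius, and $\bkap$ from the weight and the $U_p$-eigenvalues. We write $\ff^c=(\balp\circ c,\bkap\circ c)$ for the family of the $\Pi_Q^c$.

\subsection{The period}

Let $\psi$ be the character of $\bA/\QQ$ with $\psi_\infty(x)=e^{2\pi\sqrt{-1}x}$. For a finite \'etale $\QQ_v$-algebra $k$ we write $\gamma_k(s,\nu)$ for Tate's gamma factor with respect to $\psi_k=\psi_v\circ\Tr$. Put
\[\Gamma^*(s)=(2\pi\sqrt{-1})^{-s}\Gamma(s).\]
The superscript $(p)$ removes the factors at $p$ and $\infty$ from an $L$-function, and no others. The adjoint $L$-function of $\U(m)$ is $L(s,\Pi,\Ad)=L(s,\Pi,\As^{(-1)^m})$, where $\As^-=\As^+\otimes\eta$. For an ordinary polarized $\Pi$ we put
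\begin{align*}
\cE_p(\Pi,\Ad)^{-1}&=\prod_{i<j,\ i+j\leq m}\gamma_{E_p}(1,\mu_i^{}\mu_j^c)\prod_{2i\leq m}\gamma_{F_p}(1,\mu_i|_{F_p^\times}\eta_p^m),\\
\Omega(\Pi)&=L^{(p)}(1,\Pi,\Ad)\,\cE_p(\Pi,\Ad)\prod_{\sigma\in\Sigma}\prod_{i\leq j}\Gamma^*(1+a_{\sigma,i}-a_{\sigma,j}),
\end{align*}
where $\Sigma$ is any CM type. The number $\Omega(\Pi)$ depends only on $\Pi$, and it is finite and non-zero (see \S\ref{ss:proof}).

\subsection{The modified Euler factors}

Let $\ff$ and $\fg$ be Hida families over $\bI$ of ranks $n+1$ and $n\geq1$. From now on $Q$ is called arithmetic if it is so for both. A prime marks the objects attached to $\fg$.

Let $\cG$ be the Galois group of the maximal abelian extension of $E$ unramified outside $p$, viewed as a quotient of $\bA_E^\times$. Let $\chi$ be a Hecke character of $E$, unramified outside $p$, such that $\chi_\infty$ is an algebraic character $\xi=\prod_\sigma\sigma^{\xi_\sigma}$. We evaluate elements of $\bI[[\cG]]$ at $\chi$ through the character $x\mapsto\chi(x)\xi(x_p)\xi(x_\infty)^{-1}$ of $\cG$. Define integers
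\[\sh_{\sigma,i,j}=\tfrac12+a_{\sigma,i}^{}+a'_{\sigma,j}+\xi_\sigma.\]
The pair $(Q,\chi)$ is \emph{critical} if for every $\sigma$
\begin{equation}\label{eq:crit}
\sh_{\sigma,i,j}\geq1\iff i+j\leq n+1.
\end{equation}
We call $Q$ \emph{balanced} if $(Q,1)$ is critical; this is the interlacing relation of \cite{HY}. For balanced $Q$, $\chi$ of finite order and $j\in\ZZ$, the pair $(Q,\chi|\cdot|^j)$ is critical exactly when $\frac12+j$ is critical in the sense of Deligne. Following \cite{Coa,CPR}, we put
\begin{align*}
\cE_p(Q,\chi)&=\prod_{i+j\leq n+1}\gamma_{E_p}\bigl(\tfrac12,\mu_i^{}\mu_j'\chi_p\bigr)^{-1},&
\cE_\infty(Q,\chi)&=\prod_\sigma\prod_{i+j\leq n+1}\Gamma^*(\sh_{\sigma,i,j}).
\end{align*}

\subsection{Interpolation formulae}

\begin{theorem}\label{thm:main}
Assume that the balanced points are Zariski dense. After $\cO$ is enlarged, there is a unique element $L_p\in\Frac(\bI)\otimes_\bI\bI[[\cG]]$ with the following two properties.
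\begin{enumerate}
\item For every arithmetic point $Q$ there is $D\in\bI$ with $Q(D)\neq0$ and $DL_p\in\bI[[\cG]]$. Thus $L_p(Q,\chi)$ is defined for every $\chi$.
\item For every critical pair $(Q,\chi)$
\[L_p(Q,\chi)=\cE_\infty(Q,\chi)\,\cE_p(Q,\chi)\,\frac{L^{(p)}\bigl(\frac12,\Pi_Q^{}\times\Pi_Q'\otimes\chi\bigr)}{\Omega(\Pi_Q^{})\,\Omega(\Pi_Q')}.\]
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(3)] $L_p=\varepsilon[\mathfrak n]L_p^*$ for a sign $\varepsilon$ and an element $\mathfrak n\in\cG$, where $*$ is induced by the involution $x\mapsto(x^c)^{-1}$ of $\cG$.
\item[(4)] If $(Q,|\cdot|)$ is critical for some $Q$, then $L_p\neq0$.
\end{enumerate}
\end{theorem}

The density assumption and the assumption in (4) are automatic when all the weights of the two families vary independently.

\begin{corollary}\label{cor:HY}
In the setting of \cite[Theorem 1.1]{HY}, let $\bI$ be the normalization of an irreducible component of the five-variable algebra. Then $L_p(\,\cdot\,,1)$ is the function of Hsieh and Yamana, multiplied by a non-zero constant and by the inverses of the tame adjoint Euler factors that their periods omit.
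\end{corollary}

\begin{remark}
\begin{enumerate}
\item In \cite{HY} one has $F=\QQ$ and $n=2$, the prime $p>3$ is split, the levels are odd and divisible only by split primes, and the residual representations are absolutely irreducible. The root number is then $+1$. None of this is required here. If $F=\QQ$ and $p$ splits, a pair of full families has $2n+1$ weight variables. The anticyclotomic direction of $\cG$ repeats one of them, which leaves $2n+2$ variables.
\item Central values and Bessel periods in higher rank are interpolated by Y.~Liu \cite{Liu1,Liu2} and Dimitrakopoulou \cite{Dim}, and an unbalanced range for $n=2$ is treated in \cite{HHY}. These works use periods on unitary groups, which see only the central hyperplane.
\item For a fixed pair of representations the cyclotomic variable is available through modular symbols; see Januszewski \cite{Jan} and D.~Liu and Sun \cite{LS}. Januszewski also lets the pair vary, with cohomological periods that depend on a choice at each point, and the argument for (4) is his. Disegni and W.~Zhang \cite{DZ} use adjoint $L$-values as periods for a fixed pair of trivial weight. What is new in Theorem \ref{thm:main} is that the weights and the cyclotomic variable move together, with no undetermined factor at any point.
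\item Z.~Wang \cite{Wan1} interpolates Flicker--Rallis periods in Hida families, for $F=\QQ$, odd rank and split $p$. His formula is an equality of ideals involving a cohomological period and a control defect. Such factors cancel in our construction.
\item We do not identify the denominators of $L_p$ with congruence numbers, nor do we extract a square root on the central hyperplane as \cite{HY} does. Our normalization involves a complex constant, independent of $(Q,\chi)$, which we do not compute and which is absorbed by enlarging $\cO$. The algebraicity of the interpolated values (cf.\ \cite{GL,DZ}) is neither used nor proved.
\end{enumerate}
\end{remark}

\subsection{Construction of $L_p$}

We work in the cohomology of $\GL_m$ over $E$. We take eigenclasses $x,x'$ of bottom degree for $\ff,\fg$, and eigenclasses $y,y'$ of top degree for $\ff^c,\fg^c$. Up to tame Euler factors, a unit and a constant,
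\[L_p=\frac{\Ev_\RS(x\boxtimes x')\,\Ev_\FR(y)\,\Ev_\FR(y')}{\Ev_\Pet(x\boxtimes y)\,\Ev_\Pet(x'\boxtimes y')},\]
where the three maps $\Ev$ interpolate the Rankin--Selberg, Flicker--Rallis and Petersson integrals. The ratio does not depend on the scaling of the classes. It is a $p$-adic family of the relative characters of Jacquet and Rallis, whose relevance to $p$-adic $L$-functions was shown in \cite{DZ}. There are three steps:
\begin{itemize}
\item[(i)] we find eigenclasses that do not vanish at a given arithmetic point (Section \ref{sec:coh});
\item[(ii)] we construct the three evaluation maps (Section \ref{sec:cyc});
\item[(iii)] we compute their specializations (Section \ref{sec:val}), using the local results of Sections \ref{sec:open} and \ref{sec:ram} and Appendix \ref{sec:arch}.
\end{itemize}
Steps (ii) and (iii) rest on open orbits in flag varieties, as in \cite{Loe,LLS,LLSS,LS}. A single local identity gives the factors at both $p$ and $\infty$, so the elementary factors at these places combine to a unit of the Iwasawa algebra.

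\section*{Notation}

In $G_m=\GL_m$ we denote by $N_m$ the upper unipotent subgroup, by $B_m^-$ the lower Borel subgroup, by $P_m$ the stabilizer of the row vector $e=(0,\dots,0,1)$, and by $w_m$ the longest Weyl element. We embed $G_{m-1}$ in $G_m$ by $g\mapsto\diag(g,1)$, and write $G_{m,E}=\Res_{E/\QQ}G_m$. Groups act on functions by right translation.

Put $\delta(t)=\prod_i|t_i|^{i-(m+1)/2}$. Over a local field, the principal series $I(\mu)$ consists of the smooth functions with $f(bg)=\mu(b)\delta(b)f(g)$ for $b\in B_m^-$. Fix $\tau\in E^\times$ with $\tau^c=-\tau$. Put $\psi^\tau(x)=\psi(\Tr_{E/\QQ}(\tau x))$, and $\psi^\tau(u)=\psi^\tau(\sum_iu_{i,i+1})$ for a matrix $u$. The Jacquet integral
\[W_f(g)=\int_{N_m}f(ug)\psi^\tau(u)^{-1}du\]
is defined for all $\mu$ by holomorphic continuation. We use $\tau$ for the Whittaker models of $\ff$ and $\fg^c$, and replace it by $-\tau$ for $\ff^c$ and $\fg$.

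We enlarge $S$ so that it contains a prime other than $p$, and so that $2\tau$ and the discriminant of $E$ are units outside $S$. Haar measures are fixed throughout. A \emph{constant} is a non-zero complex number independent of $(Q,\chi)$.

\section{Hida families in the cohomology of $\GL_m$}\label{sec:coh}

\subsection{The ordinary complex}

Let $\bG$ be $G_{m,E}$ or a product of two such groups. Let $\cI\subset\bG(\ZZ_p)$ consist of the elements that are upper triangular modulo $p$. Let $N^r\subset\bG(\ZZ_p)$ be the group of upper unipotent elements congruent to $1$ modulo $p^r$. Put
\[\cU=B^-(\QQ_p)\cI=B^-(\QQ_p)N^0.\]
Let $T^+$ be the monoid of diagonal $t\in\bG(\QQ_p)$ with $tN^0t^{-1}\subset N^0$. It contains the element $\varpi$ equal to $\diag(p^{m-1},\dots,p,1)$ in each factor. Let $\Delta$ be the monoid generated by $\cI$ and $T^+$. Then $\cU g^{-1}\subset\cU$ for $g\in\Delta$.

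Let $R$ be a complete Noetherian semi-local $\cO$-algebra with finite residue fields, and $\kappa$ a continuous $R^\times$-valued character of the diagonal torus of $\bG(\QQ_p)$. Let $\cA_\kappa$ be the module of continuous functions $f:\bG(\QQ_p)\to R$ supported on $\cU$ with $f(bx)=\kappa(b)f(x)$ for $b\in B^-(\QQ_p)$. The monoid $\Delta$ acts on the right by
\[(f|g)(x)=f(xg^{-1})\qquad(x\in\cU).\]
The continuous dual $\cD_\kappa\simeq R[[N^0]]$ is a left $\Delta$-module, functorial in $R$.

Let $\cK_\infty$ be $\U(m)^d\,\RR_+^\times$ in each factor, with $\RR_+^\times$ embedded diagonally. Let $\cK^p$ be a neat tame level which is maximal outside $S$, and put
\[X=\bG(\QQ)\backslash\bG(\bA)/\cK^p\cI\cK_\infty.\]
A left $\Delta$-module $M$ defines a local system on $X$, whose sections satisfy $s(xk)=k_p^{-1}s(x)$. The group $H_c^q(X,M)$ carries the spherical Hecke operators and the commuting operators
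\[U_ts(x)=\sum_{u\in N^0/tN^0t^{-1}}ut\cdot s(xut)\qquad(t\in T^+).\]
The next lemma is standard in Hida theory. We recall the proof, as we need its notation.

\begin{lemma}\label{lem:complex}
The limit $e_\ord=\lim U_\varpi^{j!}$ exists on $H_c^*(X,\cD_\kappa)$. Its image is the cohomology of a bounded complex $C_\kappa$ of finite projective $R$-modules, to which each Hecke operator lifts. The complex and the lifts commute with continuous base change.
\end{lemma}

\begin{proof}
Triangulate the Borel--Serre compactification. The cochains vanishing on the boundary form a bounded complex $C^\bullet(M)$ of finite sums of copies of $M$. Its differentials, and lifts of the Hecke operators, are matrices over $\ZZ[\Delta]$ independent of $M$. The lift $U$ of $U_\varpi$ has entries in $\ZZ[\cI\varpi\cI]$ (cf.\ \cite[\S4.2]{Urb}).

Let $\mathfrak a$ be an open ideal of $R$. Take $r\geq1$ such that $\kappa\bmod\mathfrak a$ is trivial on elements congruent to $1$ modulo $p^r$. The functions $N^0/N^r\to R/\mathfrak a$ form a $\Delta$-stable submodule $\cA_{\mathfrak a}^r$ of $\cA_{\kappa\bmod\mathfrak a}$, and $\cA_{\mathfrak a}^{r+1}|\varpi\subset\cA_{\mathfrak a}^r$. Their duals $\cD_{\mathfrak a}^r$ are finite free $R/\mathfrak a$-modules with inverse limit $\cD_\kappa$. So $U^{j!}$ converges to an idempotent $e_\ord$ of $C^\bullet(\cD_\kappa)$. Since $U$ kills the kernel of $C^\bullet(\cD_{\mathfrak a}^{r+1})\to C^\bullet(\cD_{\mathfrak a}^r)$, the complex $e_\ord C^\bullet(\cD_{\mathfrak a}^r)$ is independent of $r$. It is finite projective over $R/\mathfrak a$ and commutes with base change. We let $C_\kappa$ be the limit over $\mathfrak a$.
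\end{proof}

\subsection{Classical classes}

Let $\bG=G_{m,E}$, with Lie algebra $\mathfrak g$ at infinity. We realize the representation $V_\lambda$ of highest weight $\lambda$ on the regular functions $\vartheta$ on $\bG$ with $\vartheta(bx)=\lambda(b)\vartheta(x)$ for $b\in B^-$. Let $\Pi_0$ be the generic representation of $\bG(\RR)$ with trivial infinitesimal character, in its Whittaker model. Put
\[\mathcal H^q=H^q(\mathfrak g,\cK_\infty;\Pi_0),\qquad q_m^-=\tfrac{dm(m-1)}2,\qquad q_m^+=\tfrac{dm(m+1)}2-1.\]
The space $\mathcal H^q$ vanishes outside $[q_m^-,q_m^+]$ and is a line at both ends \cite[Lemme 3.14]{Clo}. Fix cocycles $\omega_m^\pm$ spanning these lines.

If $\Pi$ is polarized of weight $\lambda$, then \S\ref{ss:trans} gives a map $V_\lambda\otimes\Pi_0\to\Pi_\infty$, written $\vartheta\otimes W\mapsto\vartheta\cdot W$, which identifies $\mathcal H^q$ with $H^q(\mathfrak g,\cK_\infty;\Pi_\infty\otimes V_\lambda^\vee)$.

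\begin{proposition}\label{prop:class}
Let $\Pi$ be ordinary and polarized, with characters $\mu$ and $\kappa$, and let $R$ be the ring of integers of a large finite extension of $\QQ_p$.
\begin{enumerate}
\item The map $f\mapsto W_f$ sends $I(\mu)$ onto the Whittaker model of $\Pi_p$.
\item Consider the generalized eigenspace of $H^q(C_\kappa)\otimes\CC$ on which $\TT_m$ has the eigenvalues of $\Pi$ and every $U_t$ has the eigenvalue $1$. It is an eigenspace, isomorphic to $\mathcal H^q\otimes(\Pi^{p\infty})^{\cK^p}$.
\item The class $[\omega,W]$ corresponding to $\omega\otimes W$ has the following property. If $f\in I(\mu)$ is supported on $\cU$, then the restriction of $[\omega,W]$ to $fV_\lambda\subset\cA_\kappa\otimes\CC$ is represented by the $V_\lambda^\vee$-valued cuspidal cocycle whose value at $Z\in\wedge^q\mathfrak g$ and $\vartheta\in V_\lambda$ has Whittaker function $(\vartheta\cdot\omega(Z))\otimes W_f\otimes W$.
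\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:ord}, the $\mu_{i,w}$ are distinct and $\mu_{j,w}\neq\mu_{i,w}|\cdot|$ for $i<j$. Hence $I(\mu)^\vee$ is isomorphic to a standard module, whose generic constituent is a submodule \cite{JS}. So $\Pi_p$ is a quotient of $I(\mu)$. The uniqueness of Whittaker functionals on $I(\mu)$ gives (1).

For large $r$ let $I^r\subset I(\mu)$ consist of the functions supported on $\cU$ whose restriction to $N^0$ factors through $N^0/N^r$. The intersection $M_r$ of $I^r\cdot V_\lambda$ with $\cA_\kappa$ is a saturated $\Delta$-stable submodule of finite rank. Modulo the maximal ideal $\mathfrak a$ of $R$ it lies between $\cA_{\mathfrak a}^r$ and some $\cA_{\mathfrak a}^{r'}$. The proof of Lemma \ref{lem:complex} and Nakayama's lemma give $C_\kappa\simeq e_\ord C^\bullet(M_r^\vee)$. Moreover
\[H_c^q(X,M_r^\vee)\otimes\CC=\Hom_\cI\Bigl(I^r,\ \varinjlim H_c^q(\,\cdot\,,V_\lambda^\vee)\Bigr),\]
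where the limit is over the levels at $p$. By \cite{FS}, the Jacquet--Shalika classification theorem and Poincar\'e duality, the generalized eigenspace of $\TT_m$ in this limit is $\mathcal H^q\otimes\Pi_p\otimes(\Pi^{p\infty})^{\cK^p}$.

It remains to consider $\Hom_\cI(I^r,\Pi_p)$, where $(U_t\phi)(f)=\sum_uut\,\phi(f|ut)$. We claim that the generalized eigenspace for $U_t=1$ is spanned by $f\mapsto W_f$. This map is fixed by $U_t$, because $f=\sum_uut(f|ut)$. It is non-zero for large $r$, as one sees from a function with small support.

Let $f^\circ\in I^r$ be equal to $1$ on $N^0$. Every $f|u\varpi^r$ is a multiple of $f^\circ$, so $\phi\mapsto\phi(f^\circ)$ is injective on the generalized eigenspace. It carries $U_t$ to the operator $(\mu\delta)(t)^{-1}\sum_uut$ on $\Pi_p^{N^0}$. A vector of $\Pi_p^{N^0}$ that dies in the Jacquet module is killed by a power of $\sum_uu\varpi$. Hence our space embeds in the generalized $\mu$-eigenspace of the normalized Jacquet module. The latter has dimension at most one, as $\mu$ is regular.
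\end{proof}

\subsection{Eigenclasses over $\bI$}\label{ss:eigen}

Let $\ff$ be a Hida family of rank $m$. By \S\ref{ss:tame} the tame conductor of $\Pi_Q$ is independent of $Q$. Lemma \ref{lem:howe} then provides a compact open subgroup $J$ of $\prod_{\ell\in S\setminus p}\bG(\QQ_\ell)$ on which $\psi^\tau$ is a character, such that the $\psi^\tau$-eigenspace of $J$ in the corresponding component of every $\Pi_Q$ is a line with a distinguished basis. Let $W^J$ be this basis vector times the normalized spherical vector outside $S$. We choose the groups $J$ for $\ff,\ff^c,\fg,\fg^c$ with the same parameters, and small enough to be neat. We take the kernel of $\psi^\tau|_J$ as the level at $S\setminus p$.

Enlarge $\cO$ to contain the values of $\psi^\tau|_J$. Let $\mathfrak I$ be the ideal of the commutative $\bI$-algebra of Hecke operators generated by
\[T-\balp(T)\ \ (T\in\TT_m),\qquad U_t-1\ \ (t\in T^+),\qquad j-\psi^\tau(j)\ \ (j\in J).\]
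Let $M^\pm(\ff)$ be the submodule of $H^{q_m^\pm}(C_{\bkap})$ killed by $\mathfrak I$. By Proposition \ref{prop:class}, a class $x\in M^\pm(\ff)$ specializes at an arithmetic point $Q$ to
\[x(Q)\cdot[\omega_m^\pm,W^J],\qquad x(Q)\in\CC.\]

\begin{proposition}\label{prop:eigen}
For every arithmetic point $Q$ and either sign there is $x\in M^\pm(\ff)$ with $x(Q)\neq0$.
\end{proposition}

\begin{proof}
Put $C=C_{\bkap}$ and $q=q_m^\pm$. Let $T_1,\dots,T_r\in\mathfrak I$ generate the image of $\mathfrak I$ in $\mathrm{End}\,H^q(C)$ over $\bI$. Over a dense open subset of $\mathrm{Spec}\,\bI[1/p]$ all the $H^i(C)$ are free and commute with base change. There the map $(T_i):H^q(C)\to H^q(C)^r$ has a kernel at each arithmetic point, so its maximal minors vanish identically. Thus $M^\pm(\ff)$ contains an element $x_0$ with zero annihilator.

Let $A$ be the completed local ring of $\bI$ at $Q$, with residue field $k$. Choose $T\in\mathfrak I$ that is invertible on every generalized eigenspace of $H^*(C\otimes k)$ except the one cut out by $\mathfrak I$. By Hensel's lemma, a lift of $T$ splits $C\otimes A$ as $C_0\oplus C_1$, where the lift is topologically nilpotent on $C_0$ and invertible on $C_1$. By Proposition \ref{prop:class}, the minimal complex of $C_0$ lies in degrees $[q_m^-,q_m^+]$ and has rank one at both ends.

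Let $\mathfrak b\subset A$ be generated by the entries of the differential adjacent to degree $q$. Then $H^q(C_0)$ is the annihilator of $\mathfrak b$ if $q=q_m^-$, and $A/\mathfrak b$ if $q=q_m^+$. In both cases $\mathfrak b$ kills it. But it contains $x_0$, which has zero annihilator in $A$ by flatness. So $\mathfrak b=0$. Hence $H^q(C_0)$ is free of rank one and maps onto $H^q(C_0\otimes k)$.

The ideal $\mathfrak I$ acts on $H^q(C_0)$ by scalars that kill $x_0$, hence by zero. By flatness $H^q(C_0)\subset M^\pm(\ff)\otimes A$, and the proposition follows.
\end{proof}

This use of minimal complexes is in the spirit of the method of Calegari and Geraghty. It requires no information on the dimension of the ordinary Hecke algebra of $\GL_m$ over $E$.

\section{Cycles and evaluation maps}\label{sec:cyc}

\subsection{The three cases}

We treat the following data simultaneously. In the last two rows $\ff$ stands for either family and $m$ for its rank.
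\[\begin{array}{c|c|c|c|c|c|c}
&\bG&\bH&\bP&\text{family}&\bchi&\omega\\ \hline
\RS&G_{n+1,E}\times G_{n,E}&G_{n,E}&G_{n,E}&\ff\boxtimes\fg&\bA_E^\times\to\cG&\omega_{n+1}^-\wedge\omega_n^-\\
\FR&G_{m,E}&G_{m,F}&P_{m,F}&\ff^c&\eta^{m-1}&\omega_m^+\\
\Pet&G_{m,E}\times G_{m,E}&G_{m,E}&P_{m,E}&\ff\boxtimes\ff^c&1&\omega_m^-\wedge\omega_m^+
\end{array}\]
Put $R=\bI[[\cG]]$ in Case RS and $R=\bI$ otherwise. We write $\bkap$ for the character of the family in the table. Case Pet is Case FR for the split algebra $E\times E$ over $E$, with $(\tau,-\tau)$ in place of $\tau$.

In \S\ref{ss:orbit} we define $z\in\bG(\QQ)$ such that $(b,h)\mapsto bzh$ is an open immersion of $B^-\times\bP$ into $\bG$.

\begin{lemma}\label{lem:stab}
If $h\in\bH(\QQ_p)$ and $b=zhz^{-1}\in B^-(\QQ_p)$, then $\bkap(b)\bchi(\det h)=1$.
\end{lemma}

\begin{proof}
In Case RS we have $h=1$. Otherwise let $x\mapsto\bar x$ be the involution that fixes $\bH$. As $B^-z\bH$ is open, $z\bar z^{-1}$ lies in $B^-w_mB^-$. The identity $b\,z\bar z^{-1}=z\bar z^{-1}\,\bar b$ shows that the diagonal entries satisfy $b_i=\bar b_{m+1-i}$. In particular $\det h$ is a norm when $m$ is even, so $\bchi(\det h)=1$ in all cases.

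It suffices to prove $\bkap(b)=1$ at arithmetic points. By \eqref{eq:csd} only the middle entry in Case FR with $m$ odd needs attention. The central character of $\Pi_Q$ is trivial on norms and on $F_\infty^\times$, hence on $\bA_F^\times$. So $\prod_i\kappa_i$ is trivial on $F_p^\times$, and by \eqref{eq:csd} so is $\kappa_{(m+1)/2}$.
\end{proof}

\subsection{The evaluation maps}

Put $g=z^{-1}\varpi^r\in\bG(\QQ_p)$, with $r$ fixed and so large that the neighbourhood $\cU g^{-1}=B^-(\QQ_p)\varpi^rN^0\varpi^{-r}z$ lies in $B^-(\QQ_p)z\bP(\QQ_p)$. By Lemma \ref{lem:stab} there is a continuous function $\Psi$, supported on $\cU g^{-1}$, which is given there by
\[\Psi(bzh)=\bkap(b)\bchi(\det h)^{-1}\qquad(b\in B^-(\QQ_p),\ h\in\bH(\QQ_p)).\]
Its translate $g^{-1}\Psi$ belongs to $\cA_{\bkap}$.

Let $\cK'$ be the intersection of $g\cK^p\cI g^{-1}$ with the finite ad\`elic points of $\bH$. Let $\cK_\infty'$ be $\U(n)^d$, $\SO(m)^d\,\RR_+^\times$ or $\U(m)^d\,\RR_+^\times$ in the three cases, and put
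\[Y=\bH(\QQ)\backslash\bH(\bA)/\cK'\cK_\infty'.\]
This manifold is oriented, as $\cK_\infty'$ is connected. Its dimension $q$ is the degree of $\omega$. The map $Y\to X$ given by $h\mapsto hg$ is proper.

For $k\in\cK'$ we have $k_p\Psi=\bchi(\det k)^{-1}\Psi$. Hence, for a local section $s$ of $\cD_{\bkap}$, the function
\[h\mapsto\bchi(\det h)\,\langle s(hg),g^{-1}\Psi\rangle\]
is right $\cK'$-invariant. This defines a morphism from the pullback of $\cD_{\bkap}$ to the constant sheaf $R$. Integration over $Y$ gives an $R$-linear map
\[\Ev:H_c^q(X,\cD_{\bkap})\longrightarrow H_c^q(Y,R)\longrightarrow R,\]
which commutes with continuous base change. When $\bG$ is a product, we apply it to exterior products $x\boxtimes x'$, formed with the product of measures.

\subsection{Period integrals}

Let $Q$ be arithmetic. In Case RS let $(Q,\chi)$ be critical; otherwise put $\chi=\bchi$ and $\xi=1$. We write $\Pi,\lambda,\mu$ for the resulting representation of $\bG(\bA)$ and its data.

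There is a non-zero $\Theta\in V_\lambda$ with
\[\Theta(xh)=\xi(\det h)^{-1}\Theta(x)\qquad(h\in\bH).\]
In Case RS this is the branching law, since \eqref{eq:crit} says that $\lambda_{\sigma,i}\geq-\lambda'_{\sigma,n+1-i}-\xi_\sigma\geq\lambda_{\sigma,i+1}$. In the other cases it follows from \eqref{eq:csd}. As $B^-z\bH$ is dense, we can normalize $\Theta$ by $\Theta(z)=1$. The specialization of $\Psi$ is then $\Theta\Psi^\sm$, where $\Psi^\sm\in I(\mu)$ is supported on $\cU g^{-1}$ and satisfies there
\begin{equation}\label{eq:Psi}
\Psi^\sm(zh)=\chi_p(\det h)^{-1}.
\end{equation}

Let $W^0$ be the value of $\omega$ on a fixed generator of the top exterior power of the tangent space of $Y$. Let $[\bH]$ be $\bH(\QQ)\backslash\bH(\bA)$ in Case RS, and its quotient by $\RR_+^\times$ otherwise.

\begin{proposition}\label{prop:period}
Let $\varphi\in\Pi$ have Whittaker function $(\Theta\cdot W^0)\otimes W_{\Psi^\sm}\otimes W$. Then
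\[\Ev([\omega,W])=C\int_{[\bH]}\varphi(h)\chi(\det h)\,dh,\]
where the constant $C$ may depend on the level.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:class}(3) to $f=g^{-1}\Psi^\sm$ and $g^{-1}\Theta\in V_\lambda$. The $p$-adic and archimedean descriptions $s_p,s_\infty$ of a section of $V_\lambda^\vee$ are related by $x_ps_p(x)=x_\infty s_\infty(x)$. Hence
\[\langle s_p(hg),g^{-1}\Theta\rangle=\xi(\det h_p)^{-1}\xi(\det h_\infty)\langle s_\infty(hg),\Theta\rangle.\]
The factors $\xi$ turn the specialization of $\bchi$ into $\chi$, and translation by $g$ turns $W_f$ into $W_{\Psi^\sm}$. So the top form on $Y$ that we obtain is $\varphi(h)\chi(\det h)$ times a fixed invariant form. Its integral computes $\Ev$, since rapidly decreasing forms compute compactly supported cohomology \cite{Bor}.
\end{proof}

\section{The critical value formulae}\label{sec:val}

\subsection{Euler products}\label{ss:euler}

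Let $k$ be a completion of $E$, $F$, $E$ in Cases RS, FR, Pet. In the last two cases let $K$ be the quadratic algebra $E\otimes_Fk$ or $k\times k$, with involution $c$ and norm $\mathrm N$. In Case RS put
\begin{align*}
Z(s,W\otimes W',\chi)&=\int_{N_n(k)\backslash G_n(k)}W(h)W'(h)\chi(\det h)|\det h|^s\,dh,\\
\gamma^+(s,\mu,\chi)&=\prod_{i+j\leq n+1}\gamma_k\bigl(s+\tfrac12,\mu_i^{}\mu_j'\chi\bigr).
\end{align*}
In the other cases put
\begin{align*}
Z(s,W,\chi)&=\int_{N_{m-1}(k)\backslash G_{m-1}(k)}W(h)\chi(\det h)|\det h|^s\,dh,\\
\gamma^+(s,\mu,\chi)&=\prod_{\substack{i<j\\ i+j\leq m}}\gamma_K(s+1,\mu_i^{}\mu_j^c\cdot\chi\circ\mathrm N)\prod_{2i\leq m}\gamma_k(s+1,\mu_i|_{k^\times}\chi).
\end{align*}
A subscript $v$ denotes the product over the places above a place $v$ of $\QQ$.

For polarized $\Pi$ of rank $m$ we have
\begin{equation}\label{eq:asai}
L^S(s,\Pi\times\Pi^c)=L^S(s,\Pi,\As^{(-1)^{m-1}})\,L^S(s,\Pi,\Ad).
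\end{equation}
The first factor on the right carries the simple pole at $s=1$, and the second is finite and non-zero there (\cite[\S2.5]{Mok}, or \cite{Fli} with \cite{Kem}). In the three cases let $\cL^S$ be
\[L^S\bigl(s+\tfrac12,\Pi_Q^{}\times\Pi_Q'\otimes\chi\bigr),\quad\Res_{s=1}L^S(s,\Pi_Q,\As^{(-1)^{m-1}}),\quad\Res_{s=1}L^S(s,\Pi_Q^{}\times\Pi_Q^c).\]
If $\varphi$ has Whittaker function $\otimes_vW_v$, normalized spherical outside $S$, then
\begin{equation}\label{eq:global}
\int_{[\bH]}\varphi(h)\chi(\det h)\,dh=C\Bigl[\cL^S\prod_{v\in S\cup\infty}Z_v(s,W_v,\chi_v)\Bigr]_{s=0}
\end{equation}
for a constant $C$. These are the formulae of Jacquet, Piatetski-Shapiro and Shalika and of Flicker \cite{Fli}; see \cite[\S3]{Zha}.

\subsection{The explicit formula}

For a tame vector $W$ put
\[\cL(W)=\Bigl[\cL^S\prod_{\ell\in S\setminus p}Z_\ell(s,W_\ell,\chi_\ell)\Bigr]_{s=0}.\]
Let $\sh$ run over the following list of positive integers:
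\begin{itemize}
\item[(RS)] $\sh_{\sigma,i,j}$ for all $\sigma$ and $i+j\leq n+1$;
\item[(FR)] $1+a_{\sigma,i}-a_{\sigma,j}$ for $\sigma\in\Sigma$ and $i<j$;
\item[(Pet)] the list of Case FR, taken twice.
\end{itemize}

\begin{proposition}\label{prop:explicit}
There are a constant $C$, depending on the level, and a unit $u\in R^\times$ such that
\[\Ev([\omega,W])=C\,u(Q,\chi)\,\frac{\cL(W)}{\gamma_p^+(0,\mu,\chi_p)}\prod_\sh\Gamma^*(\sh).\]
The factor $\gamma_p^+(0,\mu,\chi_p)^{-1}$ is finite, and it is non-zero in Cases FR and Pet. The number $\cL(W^J)$ is a constant multiple of $\cL^S|_{s=0}$.
\end{proposition}

\begin{proof}
In Case RS, each character $\nu$ occurring in $\gamma_p^+$ satisfies $\ord_p(\nu(p)|p|^{1/2})<0$ by \eqref{eq:ord} and \eqref{eq:crit}. So $\nu\neq|\cdot|^{-1/2}$, and $\gamma(\frac12,\nu)^{-1}$ is finite. In the other cases $\ord_p\nu(p)<0$ by \eqref{eq:ord} and \eqref{eq:csd}. So $\nu$ is neither $1$ nor $|\cdot|^{-1}$, and $\gamma(1,\nu)$ is finite and non-zero.

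We combine Proposition \ref{prop:period} with \eqref{eq:global}. By \eqref{eq:Psi}, the integral $\Lambda(0,\Psi^\sm,\chi_p)$ of Section \ref{sec:open} is the volume of a fixed compact open subset of $\bP(\QQ_p)$. Proposition \ref{prop:open} therefore gives
\[Z_p(0,W_{\Psi^\sm},\chi_p)=C_p\,\mu(t)\chi_p(a)\,\gamma_p^+(0,\mu,\chi_p)^{-1}.\]
Corollary \ref{cor:arch} and Lemma \ref{lem:nonzero} give
\[Z_\infty(0,\Theta\cdot W^0,\chi_\infty)=C_\infty\,\lambda(t)\xi(a)\prod_\sh\Gamma^*(\sh).\]
Here $C_p$ and $C_\infty$ are constants, and $t$ and $a$ are the \emph{same global} elements in the two formulae. So $\mu(t)\lambda(t)\chi_p(a)\xi(a)$ is the constant $\delta(t_p)^{-1}$ times the specialization of $u=\bkap(t_p)\bchi(a_p)$. The last assertion is Lemma \ref{lem:howe}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}

We enlarge $\cO$ so that $\cO[1/p]$ contains the finitely many constants attached to the level of \S\ref{ss:eigen}.

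\emph{Step 1: the periods.} Let $x\in M^-(\ff)$ and $y\in M^+(\ff^c)$, and put $D=\Ev_\Pet(x\boxtimes y)\in\bI$. By Proposition \ref{prop:explicit},
\begin{equation}\label{eq:D}
Q(D)\neq0\iff x(Q)y(Q)\neq0.
\end{equation}
In Case Pet the factor $\gamma_p^+(0,\mu,1)$ equals $\prod_{i+j\leq m}\gamma_{E_p}(1,\mu_i^{}\mu_j^c)$, where the $\mu_i$ are now the characters of $\Pi_Q$. The terms $(i,j)$ and $(j,i)$ agree. By inductivity, the term $(i,i)$ is a constant times
\[\gamma_{F_p}(1,\mu_i|_{F_p^\times})\,\gamma_{F_p}(1,\mu_i|_{F_p^\times}\eta_p).\]
So the quotient of the factors $\gamma_p^+$ of Cases Pet and FR is a constant times $\cE_p(\Pi_Q,\Ad)^{-1}$. In particular $\Omega(\Pi_Q)$ is finite and non-zero, as the tame components of $\Pi_Q$ are tempered.

By \eqref{eq:asai}, the quotient of the two formulae of Proposition \ref{prop:explicit} is, up to a constant and a unit of $\bI$, the period $\Omega(\Pi_Q)$ deprived of its Euler factors at $S\setminus p$. The inverses of these factors are interpolated by elements of $\bI$ (\S\ref{ss:tame}). Multiplying $\Ev_\FR(y)$ by them, by a unit and by a constant, we obtain $N\in\bI[1/p]$ with
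\begin{equation}\label{eq:N}
Q(N)\,x(Q)\,\Omega(\Pi_Q)=Q(D)
\end{equation}
at every arithmetic point. In the same way we attach $D'$ and $N'$ to $x'\in M^-(\fg)$ and $y'\in M^+(\fg^c)$.

\emph{Step 2: the tame Euler factors.} Write $\mathcal V(Q,\chi)$ for the numerator $\cE_\infty\cE_pL^{(p)}$ in Theorem \ref{thm:main}(2). For the places $w$ above $S\setminus p$, \S\ref{ss:tame} gives $\cP_w\in1+X\bI[X]$ such that
\[\cP=\prod_w\cP_w([\varpi_w])\in\bI[[\cG]]\]
interpolates $\prod_wL(\frac12,\Pi_{Q,w}^{}\times\Pi_{Q,w}'\otimes\chi_w)^{-1}$, where $\varpi_w$ is a uniformizer. Multiplying $\Ev_\RS(x\boxtimes x')$ by a unit and a constant, we obtain $M_0\in\bI[[\cG]][1/p]$ with
\[M_0(Q,\chi)=x(Q)x'(Q)\,\cP(Q,\chi)\,\mathcal V(Q,\chi)\]
at all critical pairs. We claim that $\cP$ divides $M_0$.

Fix $Q$ occurring in a critical pair. By \cite[Theorem 2.7]{JPSS} there is a finite sum $W$ of tame vectors, of some level, with $Z_w(s,W,1)=L(s+\frac12,\Pi_{Q,w}^{}\times\Pi_{Q,w}')$ for each $w$ above $S\setminus p$. The same vectors work after an unramified twist. We apply $\Ev_\RS$ at this level, over the coefficient ring of the single point $Q$. Propositions \ref{prop:class} and \ref{prop:explicit} give a bounded measure $M_Q$ on $\cG$ with $M_Q(\chi)=\mathcal V(Q,\chi)$ whenever $(Q,\chi)$ is critical. These $\chi$ are stable under twists of finite order, so they determine a bounded measure. Hence
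\begin{equation}\label{eq:div}
Q(M_0)=x(Q)x'(Q)\,Q(\cP)\,M_Q.
\end{equation}

Write $\cG=\cG'\times\ZZ_p$, where the second projection corresponds to the cyclotomic $\ZZ_p$-extension. Then $\bI[[\cG]]=A[[T]]$ with $A=\bI[[\cG']]$, a finite product of complete local rings. The image of $\varpi_w$ in $\ZZ_p$ is non-zero. So modulo a maximal ideal of $A$ the element $[\varpi_w]$ is a non-constant power series, and is transcendental over the residue field. As $\cP_w(0)=1$, the reduction of $\cP$ is non-zero. By the Weierstrass division theorem, $A[[T]]/\cP$ is a finite projective $A$-module, and no $Q(\cP)$ is a zero divisor.

By \eqref{eq:div} the image of $M_0$ in $(A[[T]]/\cP)[1/p]$ vanishes at a dense set of points $Q$, so it is zero. Put $M=M_0/\cP\in\bI[[\cG]][1/p]$. Cancelling $Q(\cP)$ in \eqref{eq:div}, we get
\begin{equation}\label{eq:M}
M(Q,\chi)=x(Q)x'(Q)\,\mathcal V(Q,\chi)
\end{equation}
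at every critical pair, including those where $\cP$ vanishes.

\emph{Step 3: interpolation.} Whenever $DD'\neq0$, put
\[L_p=\frac{MNN'}{DD'}.\]
By \eqref{eq:N} and \eqref{eq:M}, formula (2) holds if $Q(DD')\neq0$. An element of $\bI[[\cG]]$ is determined by its values at a dense set of points $Q$ and all $\chi$ of finite order. This shows that $L_p$ is independent of $x,y,x',y'$, and it proves uniqueness. Given an arithmetic point $Q$, we can arrange that $Q(DD')\neq0$ by Proposition \ref{prop:eigen} and \eqref{eq:D}. This proves (1) and (2).

\emph{Step 4: the functional equation and non-vanishing.} Let $Q$ be balanced and $\chi$ of finite order, so that $\chi_\infty=1$ and $\chi_p(-1)=1$. Put $\chi^*=(\chi^c)^{-1}$ and
\[B(s,\chi)=\gamma_p^+(s,\mu,\chi_p)^{-1}L^{(p)}\bigl(s+\tfrac12,\Pi_Q^{}\times\Pi_Q'\otimes\chi\bigr).\]
The gamma factor at $p$ in the global functional equation is $\prod_{i,j}\gamma_{E_p}(s+\frac12,\mu_i^{}\mu_j'\chi_p)$. We rewrite the terms with $i+j>n+1$ by means of $\gamma(s,\nu)\gamma(1-s,\nu^{-1})=\nu(-1)$ and \eqref{eq:csd}. The result is
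\[B(s,\chi)=\varepsilon_Q(s)\chi(\mathfrak n)B(-s,\chi^*).\]
Here $\varepsilon_Q(s)$ is independent of $\chi$ and holomorphic at $0$. The element $\mathfrak n$ is the prime-to-$p$ part of the conductor of $\Pi_Q^{}\times\Pi_Q'$ times the $n(n+1)$-th power of the different; it is independent of $Q$ by \S\ref{ss:tame}. Taking $\chi=1$ gives $\varepsilon_Q(0)=\pm1$. One of the two signs occurs on a dense set of points, which proves (3).

For (4) take $\chi=|\cdot|\chi_0$, with $\chi_0$ of finite order and highly ramified at every $w|p$. Then $\cE_p(Q,\chi)$ is a product of inverse epsilon factors, and the $L$-value is an absolutely convergent Euler product. So $L_p(Q,\chi)\neq0$. \qed

\subsection{Proof of Corollary \ref{cor:HY}}

We compare the two interpolation formulae at balanced points. The modified Euler factor of \cite[\S1.5]{HY}, multiplied by the local $L$-factor at $p$, is $\cE_p(Q,1)$.

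The period of \cite[\S1.3]{HY} has four factors at $p$: an index, the adjoint $L$-factor, its modification, and the norm of the essential vector. By the formulae of \cite[\S6.3]{HY} their product is
\[(1-p^{-1})^{-m}\prod_{i<j}\gamma_{\QQ_p}(1,\mu_{i,w}^{}\mu_{j,w}^{-1})^{-1}=(1-p^{-1})^{-m}\cE_p(\Pi_Q,\Ad),\]
where $w$ is either place above $p$. The tame index and the order of the component group are constant in the family.

Finally, $\Gamma^*(\sh)=\frac12\sqrt{-1}^{\,-\sh}\Gamma_\CC(\sh)$, and for balanced weights
\[\sum_{i,j}|a_{\sigma,i}^{}+a'_{\sigma,j}|=\sum_{i<j}(a_{\sigma,i}-a_{\sigma,j})+\sum_{i<j}(a'_{\sigma,i}-a'_{\sigma,j}).\]
So the powers of $\sqrt{-1}$ in Theorem \ref{thm:main}(2) cancel up to a constant, and the archimedean factors that remain are those of \cite{HY}. \qed

\section{The local integrals on the open orbit}\label{sec:open}

Here $k$ is a local field as in \S\ref{ss:euler}, archimedean or not, and we identify groups with their groups of points.

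\subsection{The open orbit}\label{ss:orbit}

In Case RS let $z=(z_{n+1},z_n)$ be the pair of unimodular integer matrices of \cite[\S1.3]{LLSS}. The stabilizer of $B^-z$ in $\bP$ is trivial by \cite[Lemma 1.1]{LLSS} and its proof.

In the other cases put $l=m-1$ and $\mathbf n(y)=\left[\begin{smallmatrix}1_l&y\\0&1\end{smallmatrix}\right]$. Define $z=\zeta_m$ inductively by
\[\zeta_1=1,\qquad\zeta_m=\zeta'\,\mathbf n(\trs e/2\tau),\qquad\zeta'=w_l\,\trs\zeta_l^{-1}.\]
Then $\det z=\pm1$. The map $(B_l^-x,y)\mapsto B_m^-x\,\mathbf n(y)$ is an open embedding of $(B_l^-\backslash G_l)(K)\times K^l$ into the flag variety. For $h\in G_l(k)$ and $y\in k^l$ we have
\begin{equation}\label{eq:orbit}
\zeta_m\,\mathbf n(y)h=\zeta'h\,\mathbf n\bigl(h^{-1}(y+\trs e/2\tau)\bigr).
\end{equation}
If $\mathbf n(y)h$ fixes $B^-\zeta_m$, then $y=0$, and $\trs h^{-1}$ lies in $P_l$ and fixes $B^-\zeta_l$. By induction the stabilizer is trivial. In all cases $\bP$ has the dimension of the flag variety, so $B^-\times\bP\to\bG$ is an open immersion.

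\subsection{The comparison}

With a right Haar measure on $\bP$, put
\[\Lambda(s,f,\chi)=\int_{\bP}f(zh)\chi(\det h)|\det h|^s\,dh.\]
Let $I^\circ(\mu)\subset I(\mu)$ consist of the functions whose support is compact modulo $B^-$ and contained in $B^-z\bP$. The integral $Z(s,W_f,\chi)$ converges for large $\mathrm{Re}\,s$, locally uniformly in $\mu$. In that range it is continuous in $f$ and holomorphic in $(s,\mu)$ \cite{BP,Jac1,JPSS}.

\begin{proposition}\label{prop:open}
There are $C\in\CC^\times$, a diagonal element $t\in\bG$ and $a\in k^\times$ such that
\begin{equation}\label{eq:open}
\gamma^+(s,\mu,\chi)\,Z(s,W_f,\chi)=C\mu(t)\chi(a)|a|^s\Lambda(s,f,\chi)
\end{equation}
for all $\mu$, $\chi$ and $f\in I^\circ(\mu)$. The element $a$ and the entries of $t$ have the form $\pm\tau^j$, with signs and exponents independent of the place.
\end{proposition}

Case RS is due to Li, Liu, Su and Sun \cite{LLSS}, and we follow their inductive idea in the other cases. A comparison of this kind for Flicker's integrals is the subject of \cite{FA}. The version needed here has a short proof, because $\Lambda$ always converges on $I^\circ(\mu)$.

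\begin{proof}
By holomorphy we may assume that $\mu$ and $\chi$ are unitary.

In Case RS the main theorem of \cite{LLSS} states that
\[\chi(\det z_n)\Lambda(s,f,\chi)=\prod_{\substack{j<i\\ i+j\leq n+1}}\nu_{ij}(-1)\prod_{i+j\leq n+1}\gamma\bigl(s+\tfrac12,\nu_{ij},\psi^\tau\bigr)\cdot Z(s,W_f,\chi),\]
where $\nu_{ij}=\mu_i^{}\mu_j'\chi$. This holds for all characters and all $f$, provided that the real exponent of $\nu_{ij}|\cdot|^{s+1/2}$ is less than $1$ for $i+j\leq n+1$ and positive otherwise. Since $\gamma(s+\frac12,\nu,\psi^\tau)=\nu(\tau)|\tau|^s\gamma_k(s+\frac12,\nu)$, we obtain \eqref{eq:open}.

In the other cases we first take $\chi=1$. Write $Z_m(s,f)=Z(s-1,W_f,1)$ and $\Lambda_m(s,f)=\Lambda(s-1,f,1)$. We take $0<\mathrm{Re}\,s<1$, where all the integrals below converge absolutely. Both functionals are distributions on $I^\circ(\mu)\simeq C_c^\infty(\bP)$ with the same equivariance under $\bP$. By the uniqueness of Haar measure,
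\[Z_m(s,\cdot\,)=C_m(s,\mu)\Lambda_m(s,\cdot\,).\]
We compute $C_m$ by induction on $m$, for $\psi_k$ and $\psi_k^{-1}$ at the same time, ignoring constants that come from Haar measures. Clearly $C_1=1$.

Put $\mu'=(\mu_1,\dots,\mu_l)$. Take $f'\in I(\mu')$ supported near $B^-\zeta'$, and $\phi\in C_c^\infty(K^l)$ supported near $\trs e/2\tau$. Define $f\in I^\circ(\mu)$ by
\[f(x\,\mathbf n(y))=|\det x|_K^{-1/2}f'(x)\phi(y)\qquad(x\in G_l(K),\ y\in K^l).\]
We can arrange that $\Lambda_m(s,f)\neq0$. For row vectors $b,v\in k^l$ put
\[\widehat\Phi(b)=\int_{k^l}\phi(y+\trs b/2\tau)\,dy,\qquad\Phi(v)=\int_{k^l}\widehat\Phi(b)\psi_k(-v\,\trs b)\,db.\]
Integrating first over the last column in the Jacquet integral, we find
\[W_f(h)=|\det h|\,W_{f'}(h)\Phi(eh)\qquad(h\in G_l(k)).\]
This holds where the Jacquet integral converges, hence for all $\mu$. So $Z_m(s,f)$ is Flicker's integral
\[\cZ(s,W_{f'},\Phi)=\int_{N_l(k)\backslash G_l(k)}W_{f'}(h)\Phi(eh)|\det h|^s\,dh.\]

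Put $\widetilde W(x)=W(w_l\trs x^{-1})$. We use the local functional equation \cite[Theorem 1]{BP}, which is that of \cite{JPSS,Jac1} when $K$ is split. For principal series it reads
\begin{equation}\label{eq:FE}
\frac{\cZ(1-s,\widetilde W,\widehat\Phi)}{\cZ(s,W,\Phi)}=\mu'(t')|\det t'|^{s-\frac12}\prod_{i<j\leq l}\gamma_K(s,\mu_i^{}\mu_j^c)\prod_{i\leq l}\gamma_k(s,\mu_i|_{k^\times}).
\end{equation}
Here $t'=(\pm\tau)^{l-1}1_l$, with a sign that is the same at all places. Note that $\det t'\in k^\times$.

The function $\tilde f(x)=f'(w_l\trs x^{-1})$ lies in $I(\tilde\mu)$ for $\tilde\mu=(\mu_l^{-1},\dots,\mu_1^{-1})$. It is supported near $B^-\zeta_l$, and $\widetilde W_{f'}$ is its Jacquet integral for $\psi_k^{-1}$. From \eqref{eq:orbit} and the substitution $h\mapsto\trs h^{-1}$ we get
\[\Lambda_m(s,f)=\int_{G_l(k)}\tilde f(\zeta_lh)\widehat\Phi(eh)|\det h|^{1-s}\,dh.\]
Integration in stages along $P_l(k)$ gives
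\begin{align*}
\Lambda_m(s,f)&=\int_{P_l(k)\backslash G_l(k)}\Lambda_l(1-s,h\tilde f)\,\widehat\Phi(eh)|\det h|^{1-s}\,dh,\\
\cZ(1-s,\widetilde W_{f'},\widehat\Phi)&=\int_{P_l(k)\backslash G_l(k)}Z_l(1-s,h\tilde f)\,\widehat\Phi(eh)|\det h|^{1-s}\,dh.
\end{align*}
As $\widehat\Phi$ is supported near $e$, we may take $h$ near $1$, and then $h\tilde f\in I^\circ(\tilde\mu)$. So $C_m(s,\mu)$ is $C_l(1-s,\tilde\mu)$, formed with $\psi_k^{-1}$, divided by the right side of \eqref{eq:FE}.

We have $\gamma(1-s,\nu^{-1},\psi_k^{-1})^{-1}=\gamma(s,\nu,\psi_k)$. By induction, the gamma factors of $C_l(1-s,\tilde\mu)$ therefore cancel exactly those of \eqref{eq:FE} with $i+j>m$. The remaining ones form $\gamma^+(s-1,\mu,1)$. This proves \eqref{eq:open} for $\chi=1$, with $\det t\in k^\times$ and $|a|=|\det t|$.

For general $\chi$, extend it to $K^\times$ and replace $f$ by $f\cdot\chi\circ\det$. This gives \eqref{eq:open} with $a=\det t\det z$.
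\end{proof}

\section{Ramified computations}\label{sec:ram}

\subsection{Howe vectors}

Let $k$ be the completion of $F$ at a place above $S\setminus p$. Put $K=E\otimes_Fk$, with ring of integers $\mathfrak o$. The different of $K/k$ is generated by an element of trace zero. So the largest fractional ideal on which $\psi^\tau$ is trivial is $\beta\mathfrak o$ for some $\beta\in k^\times$. For small $\alpha\in k^\times$ put $\epsilon=\beta/\alpha^2$ and
\[J_m=\{x\in G_m(K)\mid(x-1)_{ij}\in\alpha\epsilon^{j-i}\mathfrak o\}.\]
This group is conjugate to the principal congruence subgroup of level $\alpha$, and $\psi^\tau$ is a character of it. We take $\alpha$ so small that $\eta$ is trivial on $k\cap(1+\alpha\mathfrak o)$. The following vectors go back to Howe.

\begin{lemma}\label{lem:howe}
Let $\Pi$ be an irreducible generic representation of $G_m(K)$, and let $\alpha$ be small enough in terms of its conductor. Then the $\psi^\tau$-eigenspace of $J_m$ in the Whittaker model is spanned by a function $W^J$ with $W^J(1)=1$. In each of the three cases, with $\chi$ unramified in Case RS, the integral $Z(s,W^J,\chi)$ is a positive number independent of $s$, $\chi$ and the representations.
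\end{lemma}

\begin{proof}
The essential vector does not vanish at $1$ \cite{Mat}. After a diagonal conjugation depending on $\beta$, it gives $W_0$ with $W_0(1)=1$ that is fixed by $J_m\cap B^-$ for small $\alpha$. As $J_m=(J_m\cap N_m)(J_m\cap B^-)$, the projection of $W_0$ to the eigenspace still takes the value $1$ at $1$.

Let $W$ be in the eigenspace, and suppose that $W(h)\neq0$ with $h\in G_{m-1}(K)$. Since $h\,\mathbf n(y)=\mathbf n(hy)h$, we have $\psi^\tau((eh-e)y)=1$ whenever $\mathbf n(y)\in J_m$. This says that $eh$ is the last row of an element of $J_{m-1}$. Repeating the argument, we get $h\in N_{m-1}J_{m-1}$, with both factors rational over $k$ if $h$ is.

Thus $W|_{P_m}$ is determined by $W(1)$. Restriction to $P_m$ is injective \cite{JS}, so the eigenspace is a line. In each zeta integral the integrand is the characteristic function of a fixed compact open set.
\end{proof}

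\subsection{Euler factors in families}\label{ss:tame}

The next lemma is a form of Saha's purity theorem for families \cite{Sah}. We include a proof of the version we use.

\begin{lemma}\label{lem:pure}
Let $\mathbf t$ be a continuous $\bI$-valued pseudo-character of the absolute Galois group of a number field, and $w\nmid p$ a finite place. Consider the points $Q$ for which $Q\circ\mathbf t$ is the trace of a semisimple representation $\rho_Q$ that is pure at $w$. There is $\cP\in1+X\bI[X]$ with
\[Q(\cP)=\det(1-X\,\mathrm{Frob}_w\mid\rho_Q^{I_w})\]
for all these $Q$, and the conductor of $\rho_Q$ at $w$ is independent of $Q$.
\end{lemma}

\begin{proof}
Let $\rho$ be the semisimple representation with trace $\mathbf t$ over an algebraic closure $L$ of $\Frac(\bI)$. The trace form is non-degenerate on the span of its image. So the $\bI$-algebra $B$ generated by the image is finite over $\bI$, and $\rho$ is continuous with values in $B$. Grothendieck's monodromy theorem gives a Weil--Deligne representation $(r,N)$ in $B[1/p]$. Put $\cP=\det(1-X\,\mathrm{Frob}_w\mid\rho^{I_w})$. Its coefficients are integral over $\bI$. They are fixed by the automorphisms of $L$ over $\Frac(\bI)$, since $\rho$ is determined by its trace. Hence they lie in $\bI$.

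Extend $Q$ to a valuation ring $V$ of $L$ with residue field $\overline\QQ_p$. As $B$ is finite, $\rho$ preserves a free $V$-lattice. Its reduction $\rho'$ has semisimplification $\rho_Q$. Purity of a given weight passes to direct summands and to extensions, so $\rho'$ is pure. Up to Frobenius semisimplification, a pure Weil--Deligne representation is determined by its trace \cite[Lemma 1.4]{TY}. So $\rho'$ and $\rho_Q$ have the same Euler factor and conductor.

Decompose the $r(I_w)$-invariants of the lattice as $\bigoplus_iM_i$, according to the weights of the reduced Frobenius eigenvalues. Then $N$ maps $M_i$ to $M_{i-2}$. By purity the reduction of each of these maps is injective or surjective. Hence $\ker N$ is a direct summand that commutes with reduction, which gives the formula for $Q(\cP)$. It also shows that $\dim\rho_Q^{I_w}$ is independent of $Q$. So is the Swan conductor, because $r(I_w)$ is finite.
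\end{proof}

Let $\ff$ be a Hida family of rank $m$. Each $\Pi_Q$ has a semisimple Galois representation $\rho_Q$. By \cite{Car}, for $w\nmid p$ the component $\Pi_{Q,w}$ is tempered, and $\rho_Q$ corresponds at $w$ to $\Pi_{Q,w}|\det|^{(1-m)/2}$. In particular $\rho_Q$ is pure at $w$.

The compact ring $\bI$ embeds as a closed subring of $\prod_Q\overline\QQ_p$, and it contains the traces of the Frobenius elements outside $S$. By the Chebotarev theorem, the traces of the $\rho_Q$ form a continuous $\bI$-valued pseudo-character. We apply Lemma \ref{lem:pure} to $\rho_Q$, to $(\rho_Q^{}\otimes\rho_Q')(n)$, and to the representation $\As^{(-1)^m}(\rho_Q)(m)$ over $F$. This gives the constancy of the tame conductors and the interpolation of the inverse Euler factors used above.

\appendix
\section{Archimedean computations}\label{sec:arch}

\subsection{Translation}\label{ss:trans}

We recall the translation map of Li, Liu and Sun \cite[\S2]{LLS}. The representation $I(\lambda\delta^{-1})$ of $G_m(E_\infty)$ is dual to a standard module. So its image under $f\mapsto W_f$ is irreducible \cite[\S2]{Jac1}. This image is the only generic representation with the infinitesimal character of $V_\lambda$, hence it is $\Pi_\infty$ when $\Pi$ has weight $\lambda$. Put
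\[\vartheta\cdot W_f=W_{\vartheta f}\qquad(\vartheta\in V_\lambda,\ f\in I(\delta^{-1})).\]
This is well defined. Indeed, the kernel of $I(\delta^{-1})\to\Pi_0$ has no generic constituent, and for reasons of Gelfand--Kirillov dimension neither has its tensor product with $V_\lambda$.

The resulting map $\Pi_0\to\Pi_\infty\otimes V_\lambda^\vee$ is non-zero, as one sees by taking $\vartheta$ equal to $1$ on $N_m$. By the translation principle it is an isomorphism onto the summand with trivial infinitesimal character. By Wigner's lemma it induces an isomorphism on cohomology.

\subsection{Dependence on the weight}

Let $k$ be archimedean, and let $\Theta$, $\lambda$, $\xi$ be the local components of the objects of Section \ref{sec:cyc}. The next proposition is known in Case RS from \cite{LLS}.

\begin{proposition}\label{prop:trans}
For all $\mu$, $\chi$ and $f\in I(\mu)$, with $t$ and $a$ as in Proposition \ref{prop:open},
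\[\gamma^+(s,\mu\lambda,\chi\xi)\,Z(s,W_{\Theta f},\chi\xi)=\lambda(t)\xi(a)\,\gamma^+(s,\mu,\chi)\,Z(s,W_f,\chi).\]
\end{proposition}

\begin{proof}
We have $\Lambda(s,\Theta f,\chi\xi)=\Lambda(s,f,\chi)$, so the identity holds whenever \eqref{eq:open} holds on both sides.

In Case RS take the exponents of $\mu_i$ and $\mu_j'$ near $Ni$ and $N(j-n-\frac32)$, with $N$ large. Then the theorem of \cite{LLSS} applies to both sides and to all $f$. Both sides are meromorphic in $(s,\mu)$ by \cite[\S2]{Jac1}, so the identity holds in general.

In the other cases let $\mathrm{Re}\,s$ be large. The difference of the two sides is a distribution supported off the open orbit, on which $\bP$ acts through $\chi|\cdot|^s\circ\det$. Since $\bP$ has an open orbit on the flag variety, it has finitely many orbits (\cite{Bri} and the finiteness of real Galois cohomology). Only one orbit has trivial stabilizer, because two such points differ by a unique, hence rational, element of $\bP$. We claim that every other stabilizer contains a group $\{1+(x-1)\varepsilon\mid x>0\}$ with $\varepsilon$ a non-zero idempotent.

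Let $A\subset\mathrm M_m(k)$ be the algebra that preserves a given flag in $K^m$. Over $\CC$ it is the intersection of two Borel subalgebras, so $\dim A/\mathrm{rad}\,A=m$. The stabilizer in $\bP$ consists of the units in $1+\mathfrak a$, where $\mathfrak a=\{x\in A\mid ex=0\}$ is a right ideal. Suppose that $\mathfrak a$ has no non-zero idempotent. Then $\mathfrak a\subset\mathrm{rad}\,A$. As $\dim A/\mathfrak a=\dim eA\leq m$, we get $\mathfrak a=\mathrm{rad}\,A$ and $eA=k^m$. Hence $k^m\mathfrak a=eA\mathfrak a\subset e\mathfrak a=0$, and the stabilizer is trivial. This proves the claim.

The character $|\det|$ is non-trivial on each of these one-parameter groups. The characters by which they act on the transverse jets along the orbits form a countable set, independent of $s$. By Bruhat's theory \cite{Bru} the difference vanishes for all but countably many $s$, hence identically.
\end{proof}

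\begin{corollary}\label{cor:arch}
In the notation of Section \ref{sec:val}, put $\chi^0=\chi_\infty\xi^{-1}$, and let $\sh^0$ be the value of $\sh$ for trivial $\lambda$ and $\xi$. Then
\[Z_\infty(0,\Theta\cdot W^0,\chi_\infty)=\lambda(t)\xi(a)\prod_\sh\frac{\Gamma^*(\sh)}{\Gamma^*(\sh^0)}\cdot Z_\infty(0,W^0,\chi^0).\]
\end{corollary}

\begin{proof}
Let $\sigma:k\to\CC$ be a continuous embedding, and $\nu_\sigma$ the exponent of $\sigma$ in a character $\nu$. Applying Tate's functional equation to the derivative of a Schwartz function with respect to $\sigma(x)$, we get
\[\gamma_k(s,\nu\sigma)=\frac{2\pi\sqrt{-1}}{s+\nu_\sigma}\,\gamma_k(s,\nu).\]
Take $\mu=\delta^{-1}$ in Proposition \ref{prop:trans}. The exponent of $\sigma$ in $(\mu\lambda)_i$ is $a_{\sigma,i}$. In Case FR the exponents occurring in $\gamma^+$ are $a_{\sigma,i}+a_{\sigma c,j}$ for $\sigma\in\Sigma$ and $i+j\leq m$, and by \eqref{eq:csd} these are the numbers $\sh-1$. In Case Pet the same holds with $\sigma$ running over all embeddings. In Case RS the exponents are the numbers $\sh-\frac12$.

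So the ratio of the two factors $\gamma^+$ is $\prod_\sh\Gamma^*(s+\sh)/\Gamma^*(s+\sh^0)$. All $\sh$ and $\sh^0$ are positive and $\Pi_0$ is tempered, so we may put $s=0$.
\end{proof}

\subsection{Non-vanishing in trivial weight}

\begin{lemma}\label{lem:nonzero}
In each of the three cases $Z_\infty(0,W^0,\chi^0)\neq0$.
\end{lemma}

\begin{proof}
The functional $Z_\infty(0,\cdot\,,\chi^0)$ is non-zero, because the Kirillov model contains the compactly supported smooth functions \cite{Jac2}. In Case RS it is $\bH(\RR)$-invariant, and Sun's theorem \cite{Sun} says that such a functional does not vanish on $W^0$. In Case Pet it is the invariant pairing of $\Pi_0$ with its contragredient \cite{Bar}. The assertion is then Poincar\'e duality between $\mathcal H^{q_m^-}$ and $\mathcal H^{q_m^+}$ \cite[Chapter I]{BW}.

In Case FR (cf.\ \cite{Wan2} for an exact value) we realize $\Pi_0$ as the unitary principal series with characters $(x/|x|)^{m+1-2i}$ at each place. The functional
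\[\ell(f)=\int_{\SO(m)^d}f(h)\,dh\]
transforms under $\bH(\RR)$ by $\chi^0\circ\det$. So does $Z_\infty(0,\cdot\,,\chi^0)$, since mirabolic invariance implies full invariance for distinguished representations \cite{Kem}. The two functionals are proportional by multiplicity one \cite{AG}.

Identify the complexified tangent space of $X$ with the space of $d$-tuples of matrices of total trace zero. Its upper and lower triangular subspaces have dimension $q_m^+$, and their top exterior powers have weights $\pm(m+1-2i)_i$. Let $\mathbf b$ span the appropriate one of these two lines. By Frobenius reciprocity $\omega_m^+(Z)$ is, up to a scalar, the section
\[x\mapsto\langle\Ad(x)Z,\mathbf b\rangle\qquad(x\in\U(m)^d),\]
where the pairing comes from the trace form. The tangent space of $Y$ consists of the symmetric tuples. A generator $Z_0$ of its top exterior power is fixed by $\SO(m)^d$, so $\ell(W^0)$ is a non-zero multiple of $\langle Z_0,\mathbf b\rangle$. This number is non-zero, because the orthogonal complement of the triangular subspace is strictly triangular and contains no non-zero symmetric tuple.
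\end{proof}

\end{document}
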